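\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\near}[1]{\rightsquigarrow_{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Well-conditioned decompositions of systems of subspaces]{Quivers and well-conditioned decompositions of systems of subspaces}
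\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Principal angles reduce any two subspaces to a collection of configurations in the plane. For how many subspaces does a numerically meaningful reduction of this kind exist? We show that the answer is four. Any four real or complex subspaces, of arbitrary dimensions, lie within $\eps$ of four subspaces that split into blocks of bounded size under a change of basis with bounded condition number. Both bounds depend on $\eps$ alone. For five subspaces the statement fails even if the condition number is unrestricted. More generally, the representations of a connected quiver admit such approximations in the spectral norm exactly when the quiver is Dynkin or Euclidean. This is a metric form of the tame--wild dichotomy, and it includes a dimension-free approximate Kronecker form for rectangular matrix pencils. The proofs maximize determinants and test the maximum against perturbations of low rank. The same idea gives a sharp zone theorem for Schubert varieties.
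\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Many matrix computations are at heart questions about the relative position of a few subspaces. Canonical correlation analysis compares two column spaces. A square matrix is described by four subspaces: its graph, the graph of the identity, and the two coordinate subspaces. Matrix pencils and linear control systems lead to quadruples in the same way. In general the subspaces have different dimensions and the ambient space is very large.

For two subspaces the situation is as good as it can be. The singular value decomposition (\textsc{svd}) splits the ambient space into mutually orthogonal lines and planes, compatibly with both subspaces, and each plane carries one principal angle. This is why the usual distances between subspaces have simple formulas. Ye and Lim \cite{YL} used principal angles to compute the distance between subspaces of different dimensions, defined as the distance from a point to a Schubert variety, and showed that it does not depend on the ambient dimension.

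What remains of this picture when there are more than two subspaces? If arbitrary changes of basis are allowed, the answer is classical. Three subspaces split into pieces of dimension at most two. Four subspaces were classified by Gelfand and Ponomarev \cite{GP}, and have indecomposable pieces of every dimension. Five subspaces contain the problem of classifying pairs of matrices under simultaneous similarity. These are the \emph{finite}, \emph{tame}, and \emph{wild} cases of the representation theory of quivers \cite{DR,Gabriel,Nazarova}.

The classification is silent about distances. The change of basis that produces a canonical form may be arbitrarily ill conditioned, a familiar difficulty with the Jordan and Kronecker forms \cite{DK}. One may perturb the data first, but the bounds obtained from compactness or from random perturbations deteriorate with the dimension. Our aim is to determine when there are bounds that, like the theory of principal angles, do not involve the dimension at all.

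\subsection{Main Contributions}
Let $\F=\R$ or $\C$. We measure the distance between equidimensional subspaces by the \emph{gap} $\lVert P_{\mathbf A}-P_{\mathbf B}\rVert$, where $P_{\mathbf A}$ is the orthogonal projection onto $\mathbf A$. It equals the sine of the largest principal angle. In the case of four subspaces, our main result (see Theorem~\ref{thm:flags}) reads as follows.
\begin{quote}
\emph{There is an absolute constant $C$ such that for every $0<\eps\le 1/2$, every $n$, and all subspaces $\mathbf A_1,\dots,\mathbf A_4\subseteq\F^n$, there are subspaces $\mathbf B_i$ within gap $\eps$ of $\mathbf A_i$, an invertible matrix $g$, and a partition $\F^n=\F^{n_1}\oplus\dots\oplus\F^{n_r}$ with}
\[
g\mathbf B_i=\bigoplus\nolimits_{j=1}^r (g\mathbf B_i\cap \F^{n_j}),\qquad n_j\le\eps^{-C},\qquad \lVert g\rVert\lVert g^{-1}\rVert\le\exp(\eps^{-C}).
\]
\end{quote}
This is one case of a trichotomy that holds for all connected quivers (Theorems~\ref{thm:main} and \ref{thm:wild}). It is summarized in Table~\ref{tab:main}.

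\begin{table}[ht]
\caption{Decompositions after a perturbation of size $\eps$.}
\label{tab:main}
\centering
\renewcommand{\arraystretch}{1.4}\small
\begin{tabular}{llll}
\emph{Quiver} & \emph{Examples} & \emph{Block size} & \emph{Condition number}\\
Dynkin & three subspaces & $\le C$ & $\le\eps^{-C}$\\
Euclidean & four subspaces, pencils & $\le\eps^{-C}$ & $\le\exp(\eps^{-C})$\\
Wild & five subspaces, matrix pairs & proportional to $n$ for small $\eps$ & no bound suffices
\end{tabular}
\end{table}

Along the way we obtain three results that may be useful elsewhere:
\begin{enumerate}[\upshape (a)]
\item a sharp extension of the Fejes T\'oth zone theorem from great spheres to Schubert varieties in $\Gr(k,n)$ (Theorem~\ref{thm:zone});
\item a dimension-free lower bound for the least singular value of any matrix of noncommutative polynomials, after a small perturbation of its arguments (Theorem~\ref{thm:path});
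\item an approximate Kronecker form for pencils of any shape (Corollary~\ref{cor:pencil}).
\end{enumerate}
We take the algebraic theory of quivers as known and list what we need in Section~\ref{sec:quivers}. The analytic arguments are given in full. Earlier work is discussed in Section~\ref{sec:existing}.

\section{Representations of quivers}\label{sec:quivers}

Norms of linear maps are spectral norms, and $0<\eps\le1/2$ throughout. The letters $C$ and $c$ denote positive constants that may change from line to line. They may depend on the quiver but never on $\eps$ or on the dimension of the data. Since $\eps\le1/2$, constant factors can be absorbed into $\eps^{-C}$.

A \emph{quiver} $Q$ is a finite connected directed graph, with loops and multiple arrows allowed. It has vertex set $Q_0$ and arrow set $Q_1$, and an arrow $a$ goes from $ta$ to $ha$. A \emph{representation} $V$ consists of finite-dimensional inner product spaces $V_x$ over $\F$ and linear maps $V_a:V_{ta}\to V_{ha}$. We write
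\[
\dim V=(\dim V_x)_{x\in Q_0},\qquad \lvert\alpha\rvert=\sum\nolimits_x\lvert\alpha_x\rvert,\qquad \lvert V\rvert=\lvert\dim V\rvert,\qquad \lVert V\rVert=\max\nolimits_a\lVert V_a\rVert .
\]
We call $\lvert V\rvert$ the \emph{size} of $V$, and call $V$ a \emph{contraction} if $\lVert V\rVert\le1$. Direct sums carry the orthogonal inner product unless we say otherwise. For an inner product space $H$, the representation $M\otimes H$ has maps $M_a\otimes I_H$. It is the orthogonal sum of $\dim H$ copies of $M$.

\begin{definition}
Two representations are \emph{$K$-similar} if there is an isomorphism $g=(g_x)$ between them with $\lVert g_x\rVert\le K$ and $\lVert g_x^{-1}\rVert\le K$ for all $x$. We write $V\near{\eps,K}W$ if $W$ is $K$-similar to a representation $V'$ on the same spaces as $V$ with $\lVert V-V'\rVert\le\eps$.
\end{definition}

Approximations can be composed:
\begin{equation}\label{eq:compose}
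V\near{\eps_1,K_1}Z\oplus W,\quad W\near{\eps_2,K_2}W'\qquad\Longrightarrow\qquad V\near{\eps_1+K_1^2\eps_2,\;K_1K_2}Z\oplus W'.
\end{equation}
A statement about contractions applies to a representation of norm $M\ge1$ after dividing both the representation and the tolerance by $M$. Consequently, a bounded number of steps, each with $K$ polynomial in the reciprocal of its tolerance, can be combined with total error $\eps$ and $K\le\eps^{-C}$. One takes the successive tolerances to be suitable powers of $\eps$.

The spaces $\Hom(M,V)$ and $\Ext(M,V)$ are the kernel and cokernel of
\begin{equation}\label{eq:D}
D_{M,V}:\bigoplus\nolimits_x\Hom(M_x,V_x)\to\bigoplus\nolimits_a\Hom(M_{ta},V_{ha}),\qquad g\mapsto(g_{ha}M_a-V_ag_{ta})_a .
\end{equation}
Hence $\dim\Hom(M,V)-\dim\Ext(M,V)=\langle\dim M,\dim V\rangle$, where
\[
\langle\alpha,\beta\rangle=\sum\nolimits_x\alpha_x\beta_x-\sum\nolimits_a\alpha_{ta}\beta_{ha}.
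\]
The quiver is \emph{Dynkin} if $q(\alpha)=\langle\alpha,\alpha\rangle$ is positive definite, \emph{Euclidean} if $q$ is positive semidefinite but not definite, and \emph{wild} otherwise. A wild quiver has a dimension vector with $q(\alpha)<0$. A Euclidean quiver is either acyclic or an oriented cycle. A representation $T$ is \emph{rigid} if $\Ext(T,T)=0$, and \emph{exceptional} if in addition $\Hom(T,T)=\F$.

The following facts are standard; see \cite{CB,DR}. The ordering in (i) is due to Happel and Ringel \cite{HR}, part (ii) to Gabriel \cite{Gabriel}, the decomposition in (iv) to Kac \cite{Kac}, and the reflections in (v) to Bernstein, Gelfand, and Ponomarev \cite{BGP}.

\begin{proposition}\label{prop:facts}
Let $Q$ be acyclic.
\begin{enumerate}[\upshape (i)]
\item A rigid representation $T$ has a Zariski dense isomorphism class. Its distinct indecomposable summands $E_1,\dots,E_s$ are exceptional, $s\le\lvert Q_0\rvert$, and they can be ordered so that $\Hom(E_i,E_j)=0$ for $i<j$.
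\item If $Q$ is Dynkin, it has finitely many indecomposables. They are exceptional, and their dimension vectors are the $\alpha\ge0$ with $q(\alpha)=1$. Every dimension vector is that of a rigid representation.
\item If $Q$ is Euclidean, the integer zeros of $q$ are the multiples of a positive vector $\delta$. There is a vertex $o$ with $\delta_o=1$ whose removal leaves a Dynkin quiver. The integer solutions of $q(\alpha)=1$ form finitely many classes modulo $\mathbb Z\delta$. We call $\partial\alpha=\langle\delta,\alpha\rangle=-\langle\alpha,\delta\rangle$ the \emph{defect}. There are finitely many exceptional representations $E$ of defect zero, and there is a representation $R$ of dimension $\delta$ with $\Hom(E,R)=\Ext(E,R)=\Ext(R,E)=0$ for all of them.
\item If $Q$ is Euclidean, every dimension vector has the form $\dim T+m\delta$ with $T$ rigid and $m\ge0$, where either $m=0$ or all summands of $T$ have defect zero.
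\item Let $x$ be a sink and $\varphi:\bigoplus_{ha=x}V_{ta}\to V_x$ the sum of the incoming maps. The \emph{reflection} $V^+$ is obtained by replacing $V_x$ with $\ker\varphi$ and reversing the arrows at $x$. It annihilates the one-dimensional representation $S_x$ at $x$. On representations with no summand $S_x$, it preserves indecomposability, rigidity, and defect, and it is inverted by taking the cokernel at $x$. If $Q$ is Euclidean and we reflect at sinks in a fixed cyclic order, an indecomposable of negative defect and size $d$ is annihilated within $Cd$ steps.
\end{enumerate}
\end{proposition}

These facts are often stated over $\C$, and the real case follows. Indeed, the vanishing of $\Hom$ or $\Ext$ is a Zariski open condition, real points are Zariski dense, and real representations with isomorphic complexifications are isomorphic.

\section{Distance to Schubert varieties and degeneracy loci}\label{sec:schubert}

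A determinant of order $n$ has degree $n$, and estimates that rely on this degree must depend on $n$. Along a line of matrices with direction of rank one, however, it has degree at most one. We first use this observation where it gives a sharp constant. The result is not needed later, but it is the simplest instance of our method.

Let $1\le k<n$ and let $\mathbf A\subseteq\R^n$ have $1\le\dim\mathbf A\le n-k$. The $k$-planes that meet $\mathbf A$ nontrivially form a Schubert variety in $\Gr(k,n)$. The Grassmann distance from a $k$-plane $\mathbf X$ to this variety is the smallest principal angle $\theta_1(\mathbf X,\mathbf A)$.

\begin{theorem}\label{thm:zone}
Let $\mathbf A_1,\dots,\mathbf A_s\subseteq\R^n$ be nonzero subspaces of dimension at most $n-k$, and let $w_1,\dots,w_s>0$ satisfy $\sum_i w_i\le\pi/2$. Then there is $\mathbf X\in\Gr(k,n)$ with $\theta_1(\mathbf X,\mathbf A_i)\ge w_i$ for all $i$. The constant $\pi/2$ is optimal for all $k$ and $n$.
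\end{theorem}

\begin{proof}
Enlarge each $\mathbf A_i$ to dimension $n-k$ and let $P_i$ project onto $\mathbf A_i^\perp$. If $X$ is an orthonormal basis of $\mathbf X$, the least eigenvalue of $X^{\mathsf T}P_iX$ is $\sin^2\theta_1(\mathbf X,\mathbf A_i)$. By compactness it suffices to treat $w_i=2m_ih$, where the $m_i$ are positive integers with sum $M$ and $0<h<\pi/(4M)$. Choose $\mathbf X$ to maximize the absolute value of
\[
F(\mathbf X)=\prod_{i=1}^s\prod_{j=1}^{m_i}\det\Bigl(X^{\mathsf T}\bigl(P_i-\sin^2\bigl((2j-1)h\bigr)I\bigr)X\Bigr).
\]
Each factor is analytic and nonzero at $\mathbf A_i^\perp$, so the maximum is positive.

Suppose $\theta=\theta_1(\mathbf X,\mathbf A_i)<w_i$, with principal vector $x\in\mathbf X$. We may write $x=a\cos\theta+b\sin\theta$ with unit vectors $a\in\mathbf A_i$ and $b\in\mathbf A_i^\perp$ orthogonal to $\mathbf X'=\mathbf X\cap x^\perp$. For $\theta>0$ this follows from the eigenvector equation, and for $\theta=0$ we take $b\perp\mathbf A_i+\mathbf X$. Let $\mathbf X(t)$ be spanned by $\mathbf X'$ and $a\cos(\theta+t)+b\sin(\theta+t)$. The compression of $P_i$ to $\mathbf X(t)$ has the eigenvalue $\sin^2(\theta+t)$, so $F(\mathbf X(t))=0$ for some $\lvert t\rvert\le h$. But each factor of $F(\mathbf X(t))$ is a quadratic form in $(\cos t,\sin t)$. By M.~Riesz's lemma (see \cite[Section~2]{GKP}), a nonzero real trigonometric polynomial of degree at most $2M$ has no zero at distance less than $\pi/(4M)$ from a maximum of its absolute value. This is a contradiction.

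For optimality, take $\mathbf A_i=\mathbf A_0\oplus\mathbf L_i$, where $\dim\mathbf A_0=n-k-1$ and the $\mathbf L_i$ are lines in a plane $\mathbf P\perp\mathbf A_0$. If $\sum_i w_i>\pi/2$, we can choose them so that every line in $\mathbf P$ makes an angle less than $w_i$ with some $\mathbf L_i$. Every $k$-plane meets $\mathbf A_0\oplus\mathbf P$, and so has $\theta_1(\mathbf X,\mathbf A_i)<w_i$ for some $i$.
\end{proof}

We now pass to a more flexible version of this argument, in an affine chart of a product of Grassmannians. Let $X=(X_a)$ range over tuples of matrices of fixed sizes, and put
\[
\Pi(X)=\sum\nolimits_a\log\det(I+X_a^*X_a).
\]
We say that a tuple $Y$ has \emph{rank one} if one of its components has rank one and the others vanish. The concavity of $\log\det$ gives two inequalities:
\begin{align}
\Pi(X+Y)-\Pi(X)&\le2\sum\nolimits_a\rank Y_a &&\text{if }\lVert Y\rVert\le1,\label{eq:pen1}\\
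\Pi(X+Y)+\Pi(X-Y)-2\Pi(X)&\le2\log(1+\lVert Y\rVert^2)&&\text{if $Y$ has rank one.}\label{eq:pen2}
\end{align}
For \eqref{eq:pen1}, bound each term by $\tr\bigl((I+X_a^*X_a)^{-1}(X_a^*Y_a+Y_a^*X_a+Y_a^*Y_a)\bigr)$ and use $\lVert(I+X_a^*X_a)^{-1}X_a^*\rVert\le1/2$. For \eqref{eq:pen2}, note that the two matrices $I+(X_a\pm Y_a)^*(X_a\pm Y_a)$ have mean $I+X_a^*X_a+Y_a^*Y_a$.

\begin{lemma}\label{lem:max}
Let $\Psi$ be an upper semicontinuous function of $X$ with values in $[-\infty,\infty)$, not identically $-\infty$. Suppose that for every $X$ and every $Y$ of rank one, the function $t\mapsto\Psi(X+tY)$ on $\R$ is identically $-\infty$ or extends to a subharmonic function $g$ on $\C$ with $g(t)\le\log^+\lvert t\rvert+\mathrm{const}$. Then $\Psi-\Pi$ attains its global maximum at a point with $\lVert X\rVert\le4$.
\end{lemma}

\begin{proof}
The function $g(t)-\log\lvert t+\sqrt{t^2-1}\rvert$ is subharmonic and bounded above on $\C\setminus[-1,1]$. The maximum principle \cite{Ransford} gives the Bernstein--Walsh inequality
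\[
g(\sigma)\le\max\nolimits_{[-1,1]}g+\log2\sigma,\qquad\sigma\ge1.
\]
Suppose that some $X_a$ has a singular value $\sigma>4$, and let $Y$ be the corresponding rank-one direction $uv^*$. We can replace $\sigma$ by a number in $[-1,1]$ so that $\Psi$ decreases by at most $\log2\sigma$. At the same time $\Pi$ decreases by at least $\log((1+\sigma^2)/2)>\log2\sigma$. Repeating this, we see that the supremum of $\Psi-\Pi$ equals its supremum over the compact set $\lVert X\rVert\le4$, where it is attained.
\end{proof}

A \emph{path matrix} $L$ is given by two lists of vertices $(x_i)$ and $(y_j)$ and, for each pair $(j,i)$, a linear combination of paths from $x_i$ to $y_j$. Paths of length zero are allowed. Substituting a representation $V$ gives a linear map $L(V):\bigoplus_iV_{x_i}\to\bigoplus_jV_{y_j}$. When $Q$ has one vertex, $L$ is simply a matrix of noncommutative polynomials.

\begin{theorem}\label{thm:path}
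For every path matrix $L$ there is a constant $C$ with the following property. Suppose $\lVert V\rVert\le2$ and $L$ is injective at some representation of dimension $\dim V$. Then there is $W$ with $\lVert W-V\rVert\le\eps$ and
\[
\lVert L(W)\xi\rVert\ge\eps^C\lVert\xi\rVert\quad\text{for all }\xi.
\]
\end{theorem}

\begin{proof}
Constants in this proof depend on $L$. Let $\ell$ bound the lengths of its paths. Suppose that every $Y_a$ has rank at most $r$. In the expansion of $L(V+tY)$, the terms involving $t$ are bounded in number and each has rank at most $r$. So in a suitable orthonormal basis at most $Cr$ rows depend on $t$, each with degree at most $\ell$. By the Cauchy--Binet formula, $\det\bigl(L(V+tY)^*L(V+tY)\bigr)$ is a polynomial in $t\in\R$ of degree at most $\nu r$, where $\nu\ge1$ depends only on $L$. This holds for every base point $V$. Lemma~\ref{lem:max} therefore applies to
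\[
\Psi(X)=\nu^{-1}\log\det\bigl(L(V+\eps X/4)^*L(V+\eps X/4)\bigr).
\]
Let $X$ be the maximizer and $W=V+\eps X/4$.

If $\lVert Y\rVert\le1$ and $\rank Y_a\le r$, then $p(t)=\exp(\nu\Psi(X+tY))$ is a polynomial of degree at most $\nu r$ with $p(0)>0$. By maximality and \eqref{eq:pen1}, we have $0\le p(t)\le e^{2\nu r\lvert Q_1\rvert}p(0)$ on $[-1,1]$. Markov's inequality bounds $\lvert p'\rvert/p(0)$ on this interval. Hence there is $c_r>0$, depending only on $L$ and $r$, such that
\begin{equation}\label{eq:robust}
L(W+Y)\text{ is injective whenever }\lVert Y\rVert\le c_r\eps\text{ and }\rank Y_a\le r\text{ for all }a.
\end{equation}

It remains to turn an approximate null vector into an exact one by a perturbation of bounded rank. Let $\xi=(\xi_i)$ be a unit vector. Let $U_x\subseteq W_x$ be spanned by the vectors $W(\pi)\xi_i$, where $\pi$ runs over the paths from $x_i$ to $x$ of length at most $\ell$. Define $U_x^+$ in the same way with length at most $\ell+1$. The dimensions of these spaces are at most some $r=r(L)$, and $W$ maps $U$ into $U^+$.

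Let $\mathcal K$ be the compact semialgebraic set of pairs $(Z,\eta)$, where $Z$ is a representation on $U^+$ with $\lVert Z\rVert\le3$ and $\eta\in\bigoplus_iU_{x_i}$ is a unit vector. On $\mathcal K$ consider the real polynomial
\[
F(Z,\eta)=\lVert L(Z)\eta\rVert^2+\sum\nolimits_{i,\pi}\dist\bigl(Z(\pi)\eta_i,U\bigr)^2,
\]
where $\pi$ runs over the paths from $x_i$ of length at most $\ell$. In orthonormal bases adapted to $U\subseteq U^+$, only finitely many pairs $(\mathcal K,F)$ can occur. The compression $Z^0$ of $W$ to $U^+$ satisfies $F(Z^0,\xi)=\lVert L(W)\xi\rVert^2$.

If $F$ has no zero on $\mathcal K$, then $\lVert L(W)\xi\rVert\ge c$ and we are done. Otherwise \L ojasiewicz's inequality \cite[Corollary~2.6.7]{BCR} says that the distance to the zero set is at most $CF^c$ on $\mathcal K$. So $F$ has a zero $(Z,\eta)$ with $\lVert Z-Z^0\rVert\le C\lVert L(W)\xi\rVert^c$. Extend $Y=Z-Z^0$ by zero on the orthogonal complement of $U^+$. Then $W+Y$ agrees with $Z$ on $U$, and all the vectors $Z(\pi)\eta_i$ lie in $U$. Induction on the length of $\pi$ gives $(W+Y)(\pi)\eta_i=Z(\pi)\eta_i$, whence $L(W+Y)\eta=0$. By \eqref{eq:robust}, $C\lVert L(W)\xi\rVert^c>c_r\eps$.
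\end{proof}

\section{Invariant subspaces of a single matrix}\label{sec:single}

The indecomposables of a Euclidean quiver depend on one continuous parameter, which behaves like an eigenvalue. To control it we need the case of a single loop, over both fields. We make no attempt to optimize the bounds.

\begin{proposition}\label{prop:single}
Every $A\in\F^{n\times n}$ with $\lVert A\rVert\le1$ satisfies
\[
A\near{\eps,K}\bigoplus\nolimits_{j=1}^N\Lambda_j\otimes I_{H_j},\qquad N\le\eps^{-C},\quad K\le\exp(\eps^{-C}),
\]
where each $\Lambda_j$ is a scalar or, if $\F=\R$, possibly a $2\times2$ matrix.
\end{proposition}

The proof requires two lemmas. A \emph{subquotient} of a matrix $B$ is its compression to $\mathbf X\cap\mathbf Y^\perp$, where $\mathbf Y\subseteq\mathbf X$ are invariant subspaces. The diagonal blocks of a block Schur form are subquotients.

\begin{lemma}\label{lem:resolvent}
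If $\lVert A\rVert\le1$, there is $B\in\F^{n\times n}$ with $\lVert B-A\rVert\le\eps$ such that every subquotient $B_0$ of $B$ satisfies
\[
\lVert(z-B_0)^{-1}\rVert\le C\eps^{-1}r^{-3}
\]
whenever $\lvert z\rvert\le3$, $0<r\le1$, and $z$ is at distance at least $r$ from the spectrum of $B_0$.
\end{lemma}

\begin{proof}
Let $\mu$ be normalized area measure on the disc $\lvert z\rvert\le4$. The continuous function
\[
\Psi(X)=\int\log\lvert\det(z-A-\eps X/4)\rvert\,d\mu(z)
\]
satisfies the hypothesis of Lemma~\ref{lem:max}, since the determinant is affine along directions of rank one. Let $X$ be the maximizer and $B=A+\eps X/4$. For unit vectors $u,v\in\F^n$ put $f(z)=v^*(z-B)^{-1}u$, so that $\det(z-B-tuv^*)=(1-tf(z))\det(z-B)$. Comparing $X$ with $X\pm4tuv^*/\eps$ and using \eqref{eq:pen2}, we get
\begin{equation}\label{eq:second}
\int\log\lvert1-t^2f^2\rvert\,d\mu\le2\log(1+16t^2/\eps^2),\qquad t>0.
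\end{equation}
We will integrate this using the elementary identity
\[
\int_0^\infty\log\lvert1-t^2w^2\rvert\,\frac{dt}{t^2}=\pi\lvert\Im w\rvert,\qquad w\in\C.
\]
The corresponding integral over $[\tau,\infty)$ is nonnegative for every $\tau>0$. Indeed, replacing $w$ by $\lvert w\rvert$ does not increase the integrand, and for $w>0$ the integrand is first negative and then positive, with total integral zero. Now integrate \eqref{eq:second} against $dt/t^2$ over $[\tau,\infty)$. The order of integration may be exchanged because $\log^+\lvert f\rvert$ is integrable. Letting $\tau\to0$, Fatou's lemma gives
\begin{equation}\label{eq:Im}
\int\lvert\Im f\rvert\,d\mu\le8/\eps.
\end{equation}

We claim that for all unit vectors $u,v\in\C^n$,
\begin{equation}\label{eq:weighted}
\int\lvert f(z)\Im z\rvert\,d\mu(z)\le C/\eps.
\end{equation}
If $\F=\C$, apply \eqref{eq:Im} to $u$ and $iu$. If $\F=\R$, it suffices to treat real $u$ and $v$. Since $v^{\mathsf T}(z-B)^{-1}Bu=zf(z)-v^{\mathsf T}u$ and $\lVert B\rVert\le2$, inequality \eqref{eq:Im} also gives $\int\lvert\Im(zf)\rvert\,d\mu\le16/\eps$. The claim follows from $f\Im z=\Im(zf)-\bar z\Im f$.

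The resolvent of a subquotient is the compression of the resolvent of $B$. So \eqref{eq:weighted} holds for $f(z)=v^*(z-B_0)^{-1}u$ as well. Let $z_0$ and $r$ be as in the statement. Then $f$ is holomorphic in the open disc of radius $r$ about $z_0$, and $\lvert f\rvert^{1/3}$ is subharmonic there. Writing $\operatorname{avg}$ for the mean over this disc, H\"older's inequality yields
\[
\lvert f(z_0)\rvert\le\bigl(\operatorname{avg}\lvert f\rvert^{1/3}\bigr)^3\le\operatorname{avg}\lvert f\Im z\rvert\cdot\bigl(\operatorname{avg}\lvert\Im z\rvert^{-1/2}\bigr)^2\le\frac{C}{\eps r^2}\cdot\frac Cr.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:nil}
Let $0<\eta\le1$. If $\lVert G^2\rVert\le\eta$, then $G$ is within $2\eta^{1/2}$ of a matrix with square zero. If $\lVert G\rVert\le4$ and $\lVert G^3\rVert\le\eta$, then $G$ is within $C\eta^{1/4}$ of a matrix with cube zero.
\end{lemma}

\begin{proof}
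For the first statement, which in fact holds for all $\eta>0$, let $P$ project onto the left singular vectors of $G$ with singular values above $\eta^{1/2}$. Then $\lVert GP\rVert\le\eta^{1/2}$ and $\lVert(I-P)G\rVert\le\eta^{1/2}$, so $PG(I-P)$ is the required matrix.

For the second, define $P$ in the same way from $G^2$. Then $\lVert GP\rVert\le\eta^{1/2}$ and $\lVert(I-P)G^2\rVert\le\eta^{1/2}$. The compression $G_1$ of $G$ to $\ker P$ therefore has $\lVert G_1^2\rVert\le5\eta^{1/2}$. Let $G_1'$ be its approximation with square zero. The matrix $PG(I-P)+G_1'$ has cube zero and is within $C\eta^{1/4}$ of $G$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:single}]
We first find $B'$ within $2\eps$ of $A$ whose minimal polynomial has degree $m\le\eps^{-C}$. Take $B$ from Lemma~\ref{lem:resolvent} and put $r=c\eps^5$ with $c$ small.

Suppose $\F=\C$. Divide the disc $\lvert z\rvert\le2$ into at most $Cr^{-2}$ cells, each within distance $2r$ of a point $w$ of the disc. Take a block Schur form of $B$ in which the eigenvalues are grouped by cell. For a diagonal block $B_0$, Cauchy's formula on $\lvert z-w\rvert=3r$ gives
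\[
\lVert(B_0-w)^3\rVert\le(3r)^4\cdot C\eps^{-1}r^{-3}\le Cr/\eps.
\]
By Lemma~\ref{lem:nil}, $B_0$ is within $\eps$ of a matrix annihilated by $(z-w)^3$. Make this replacement in every diagonal block. The total change is block diagonal in an orthonormal basis, so its norm is at most $\eps$. The result is annihilated by the product of the cubics.

Suppose $\F=\R$. The same argument handles the eigenvalues with $\lvert\Im z\rvert\le r$, using conjugation-invariant cells and real $w$. Group all the other eigenvalues into one block $B_0$. Let $P$ be its spectral projection for the upper half-plane. Integration around the upper half of the disc of radius $3$ gives $\lVert P\rVert\le C\eps^{-1}r^{-3}$. The map $x\mapsto\Re x$ identifies $\im P$ with the real space of $B_0$, has inverse $2P$, and commutes with $B_0$. We apply the complex case to $B_0|_{\im P}$ with tolerance $\eps/(2\lVert P\rVert)$ and transport the result back. This changes $B_0$ by at most $\eps$, and the new block is annihilated by a polynomial $p\bar p$ of degree at most $\eps^{-C}$. So $B'$ exists in both cases.

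Next we separate the eigenvalues. Factor the minimal polynomial of $B'$ into irreducibles over $\F$. The kernels of the partial products give a block triangular form with at most $m$ diagonal blocks. Each is a scalar or, over $\R$, satisfies $(B_1-x)^2=-y^2I$ with $x\in\R$ and $y>0$. If $y<\eps$, Lemma~\ref{lem:nil} lets us change the block by at most $2\eps$ so that it becomes triangular with two scalar blocks. Now there are at most $2m$ blocks. Adding to them, one at a time, suitable scalars in $[0,\eps]$, we make the real parts of the eigenvalues of distinct blocks differ by at least $\gamma=\eps/(4m)$.

The resulting matrix $B''$ is within $5\eps$ of $A$. It is annihilated by a polynomial with at most $4m$ roots, which are simple and $\gamma$-separated. Its spectral projections are Lagrange polynomials in $B''$, so their norms are at most $(C/\gamma)^{4m}$. Hence the addition map from the orthogonal sum of the eigenspaces is an $\exp(\eps^{-C})$-similarity. Over $\R$ we use one complex eigenspace from each conjugate pair, embedded by $x\mapsto\Re x$. On it $B''$ acts as an orthogonal sum of equal $2\times2$ blocks. Finally, replace $\eps$ by $\eps/5$.
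\end{proof}

\section{Well-conditioned decompositions}\label{sec:main}

We are ready for the main theorem.

\begin{theorem}\label{thm:main}
Let $Q$ be Dynkin or Euclidean. There is a constant $C=C(Q)$ such that every contraction $V$ over $\R$ or $\C$ satisfies
\[
V\near{\eps,K}W_1\oplus\dots\oplus W_r,\qquad\lvert W_j\rvert\le d,
\]
with the following bounds:
\begin{enumerate}[\upshape (i)]
\item $d\le C$ and $K\le\eps^{-C}$ if $Q$ is Dynkin, and the $W_j$ may be taken indecomposable;
\item $d\le\eps^{-C}$ and $K\le\exp(\eps^{-C})$ if $Q$ is Euclidean.
\end{enumerate}
\end{theorem}

Part (ii) cannot be proved by moving $V$ into general position. A Euclidean acyclic quiver has exceptional representations of arbitrarily large size, and almost every representation with the dimension vector of one of these is indecomposable. Our perturbation has to break such a representation into small pieces. The same examples show that $d$ must tend to infinity as $\eps\to0$.

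The proof has three parts. We first treat dimension vectors whose general representation has only small summands (Lemmas~\ref{lem:split} and \ref{lem:balanced}). We then treat summands of a given size $d$, with explicit dependence on $d$ (Lemma~\ref{lem:reflect}). Lastly we show that larger summands can always be avoided.

\begin{lemma}\label{lem:split}
Let $E$ be exceptional, and let $V^1$ satisfy $\Hom(E,V^1)=\Ext(E,V^1)=\Ext(V^1,E)=0$. If $\lVert V\rVert\le2$ and $\dim V=m\dim E+\dim V^1$, then
\[
V\near{\eps,K}(E\otimes\F^m)\oplus W^1,\qquad K\le\eps^{-C},
\]
for some $W^1$ with $\lVert W^1\rVert\le\lVert V\rVert+\eps$. The constant $C$ depends only on $E$.
\end{lemma}

\begin{proof}
Let $\mathcal C=\bigoplus_x\Hom(E_x,V_x)$ with the Frobenius norm, and let $D=D_{E,V}$ be as in \eqref{eq:D}. The bilinear pairing $\tau(f,g)=\sum_x\tr(f_xg_x)$ identifies $\bigoplus_x\Hom(V_x,E_x)$ with the dual of $\mathcal C$. The transpose of $D_{V,E}$ is
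\[
B:\bigoplus\nolimits_a\Hom(E_{ha},V_{ta})\to\mathcal C,\qquad(B\phi)_x=\sum\nolimits_{ha=x}V_a\phi_a-\sum\nolimits_{ta=x}\phi_aE_a .
\]
Thus $f$ is a morphism $V\to E$ exactly when $\tau(f,\cdot)$ vanishes on $\im B$. After fixing orthonormal bases of the $E_x$, the product $L=DB$ is a path matrix in $V$ that depends only on $E$.

We check that $L$ is injective at $V^0=(E\otimes\F^m)\oplus V^1$. There $B$ is injective because $\Ext(V^0,E)=0$. An element $g\in\ker D\cap\im B$ is a morphism $E\to V^0$ with $\tau(f,g)=0$ for every morphism $f:V^0\to E$. Its component in $V^1$ vanishes and its components in the $m$ copies of $E$ are scalars. Taking $f$ to be the projections onto these copies gives $g=0$.

By Theorem~\ref{thm:path} there is $W$ within $\eps$ of $V$ at which $DB$ has a left inverse $(DB)^\dagger$ of norm at most $\eps^{-C}$. From now on $D$ and $B$ are evaluated at $W$. We have $\dim\ker D\ge\langle\dim E,\dim V^0\rangle=m$. Choose an $m$-dimensional subspace $H\subseteq\ker D=\Hom(E,W)$ and put
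\[
\Gamma=P_H\bigl(I-B(DB)^\dagger D\bigr):\mathcal C\to H .
\]
This map is the identity on $H$, vanishes on $\im B$, and has norm at most $\eps^{-C}$. With $(e_i)$ the orthonormal basis of $E_x$, define $\iota:E\otimes H\to W$ and $\rho:W\to E\otimes H$ by
\[
\iota_x(e\otimes g)=g_xe,\qquad\rho_x(v)=\lvert E\rvert\sum\nolimits_ie_i\otimes\Gamma(ve_i^*).
\]
Then $\iota$ is a morphism, and the components of $\iota$ and $\rho$ have norm at most $\eps^{-C}$.

Let $\lambda$ be a linear functional on $H$ and $f=(I\otimes\lambda)\rho$. Testing on the elements $ve_i^*$ shows that $\tau(f,g)=\lvert E\rvert\lambda(\Gamma g)$ for all $g\in\mathcal C$. This vanishes on $\im B$, so $f$ is a morphism. As $\lambda$ is arbitrary, $\rho$ is a morphism. For $g\in H$, the endomorphism $fg$ of $E$ is a scalar with trace $\lvert E\rvert\lambda(g)$, so it equals $\lambda(g)I$. Therefore $\rho\iota=I$. With $W^1=\ker\rho$, the map $(u,w)\mapsto\iota u+w$ is an isomorphism $(E\otimes H)\oplus W^1\to W$, and its inverse is $(\rho,I-\iota\rho)$.
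\end{proof}

\begin{lemma}\label{lem:balanced}
Let $Q$ be acyclic and Dynkin or Euclidean, and let $T=\bigoplus_{i=1}^sE_i\otimes\F^{m_i}$ be rigid with distinct indecomposables $E_i$. The constants below depend only on $Q$ and the $E_i$.
\begin{enumerate}[\upshape (i)]
\item Every contraction $V$ of dimension $\dim T$ satisfies $V\near{\eps,K}T$ with $K\le\eps^{-C}$.
\item If $Q$ is Euclidean and every $E_i$ has defect zero, then every contraction $V$ of dimension $\dim T+m\delta$ satisfies
\[
V\near{\eps,K}T\oplus\bigoplus\nolimits_{j=1}^NM_j\otimes H_j,\qquad\dim M_j\in\{\delta,2\delta\},\quad N\le\eps^{-C},\quad K\le\exp(\eps^{-C}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Order the $E_i$ as in Proposition~\ref{prop:facts}(i) and split them off in turn by Lemma~\ref{lem:split}. At step $i$ we take $V^1=\bigoplus_{j>i}E_j\otimes\F^{m_j}$, with the additional summand $R\otimes\F^m$ in case (ii). There are at most $\lvert Q_0\rvert$ steps, so the combined $K$ is polynomial in $1/\eps$. This proves (i). It reduces (ii) to a representation of dimension $m\delta$ and norm at most $2$.

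Let $Q'$ be the Dynkin quiver obtained by removing the vertex $o$. The restriction of $\delta$ to $Q'$ has $q=1$, so it is the dimension vector of an exceptional representation $E$ of $Q'$. By (i), we may arrange that the restriction of our representation to $Q'$ is $E\otimes\F^m$. Since $\delta$ lies in the radical of $q$ and $\delta_o=1$, the values of $\delta$ at the other ends of the arrows at $o$ add up to $2$. Thus, in bases of the $E_x$, the maps at $o$ consist of exactly two $m\times m$ blocks. Raise the small singular values of the first block to a suitable power of $\eps$, and change basis at $o$ so that this block becomes the identity. So far $K$ is still polynomial.

The second block is now a matrix $A$ of norm at most $\eps^{-C}$. The representation has spaces $\F^{\delta_x}\otimes\F^m$ and maps
\[
G_a\otimes I+G_a'\otimes A,
\]
where $G_a$ and $G_a'$ are fixed. Applying $I\otimes S$ at every vertex conjugates $A$ by $S$ and changes nothing else. Proposition~\ref{prop:single} therefore completes the proof, with $(M_j)_a=G_a\otimes I+G_a'\otimes\Lambda_j$.
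\end{proof}

\begin{lemma}\label{lem:reflect}
Let $Q$ be acyclic and Euclidean. Let $T$ be rigid, and suppose that its indecomposable summands of nonzero defect have defects of the same sign and size at most $d$, where $d\ge1$. Then every contraction $V$ of dimension $\dim T$ satisfies $V\near{\eps,K}T'$, where $T'\cong T$ is an orthogonal sum of indecomposables and
\[
\log K\le Cd\bigl(d+\log(1/\eps)\bigr),\qquad C=C(Q).
\]
\end{lemma}

\begin{proof}
Taking adjoints reverses the arrows and the sign of the defect, so we may assume that the nonzero defects are negative. Let $x$ be a sink. We claim that the conclusion for $T^+$ with parameters $(\eps/C,K)$ implies the conclusion for $T$ with parameters $(\eps,CK/\eps)$.

Let $S=\bigoplus_{ha=x}V_{ta}$ and let $\varphi:S\to V_x$ be the sum of the incoming maps. Perturb $\varphi$ by at most $\eps/2$ so that it has maximal rank and its nonzero singular values are at least $\eps/2$. The corresponding map for $T$ also has maximal rank, by Proposition~\ref{prop:facts}(i). Hence $V^+$, with the induced norm on $\ker\varphi$, is a contraction of dimension $\dim T^+$.

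Let $W^+$ be within $\eps'$ of $V^+$ and $K$-similar to an orthogonal sum of indecomposables that is isomorphic to $T^+$. Its maps at $x$ form a map $\iota:\ker\varphi\to S$ within $C\eps'$ of the inclusion. For small $\eps'$ this map is injective, and there is an isometry $O$ of $S$ with $O(\im\iota)=\ker\varphi$ and $\lVert O-I\rVert\le C\eps'$. One may take the rotation through the principal angles. Define $W$ by using $\varphi O$ at $x$ and the maps of $W^+$ elsewhere. For $\eps'=\eps/C$ it is within $\eps$ of the original $V$.

The orthogonal complement of $\im\varphi$ splits off from $W$ as copies of $S_x$. Since $\ker(\varphi O)=\im\iota$, the rest of $W$ is $(C/\eps)$-similar to the inverse reflection of $W^+$, in which $S/\im\iota$ carries the quotient norm. With quotient norms, inverse reflection preserves both $K$-similarity and orthogonal sums. The claim now follows from Proposition~\ref{prop:facts}(v).

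After at most $Cd$ reflections, only summands of defect zero remain. These come from a finite list, since $Q$ has finitely many orientations. Apply Lemma~\ref{lem:balanced}(i) with tolerance $\eps_1=\eps C^{-Cd}$ and undo the reflections. We obtain $K\le\eps_1^{-C}(C/\eps_1)^{Cd}$.
\end{proof}

The last lemma says that large summands occur only when the defect is small compared with the dimension. For a Euclidean quiver, write the dimension vector of an exceptional representation as $\xi+s\delta$, with $\xi\ge0$ and the integer $s\ge0$ as large as possible. We call $s$ its \emph{length}. By Proposition~\ref{prop:facts}(iii), $\xi$ belongs to a finite set.

\begin{lemma}\label{lem:long}
Let $Q$ be acyclic and Euclidean. There is $s_0=s_0(Q)$ with the following property. Let $T$ be rigid of dimension $\alpha$, and suppose that the greatest length $s$ of an indecomposable summand of nonzero defect is at least $s_0$. Then:
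\begin{enumerate}[\upshape (i)]
\item all nonzero defects of its indecomposable summands have the same sign, $\partial\alpha\ne0$, and $s\le C\lvert\alpha\rvert/\lvert\partial\alpha\rvert$;
\item $\alpha=\beta+\gamma$, where $\beta$ is a dimension vector of the form in Lemma~\ref{lem:balanced}(ii), $\gamma\ge0$, and $\lvert\gamma\rvert\le C\lvert\partial\alpha\rvert$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $C_0\ge1$ bound $\lvert\xi\rvert$, $\lvert\partial\xi\rvert$, and $\lvert\langle\xi,\xi'\rangle\rvert$ on the finite set above, and put $s_0=2C_0^2$. List the indecomposable summands of nonzero defect with multiplicity. Let their dimensions be $\xi_i+s_i\delta$ and their defects $\partial_i$, for $i=1,\dots,h$. As $T$ is rigid,
\[
0\le\langle\xi_i+s_i\delta,\xi_j+s_j\delta\rangle=\langle\xi_i,\xi_j\rangle+s_i\partial_j-s_j\partial_i .
\]
Exchanging $i$ and $j$ and dividing by $\lvert\partial_i\partial_j\rvert\ge1$ gives $\lvert s_i/\partial_i-s_j/\partial_j\rvert\le C_0$. One of these ratios has modulus at least $s/C_0\ge2C_0$. So all of them have the same sign and modulus at least $s/(2C_0)$. It follows that
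\[
h\le\lvert\partial\alpha\rvert\le C_0h,\qquad\lvert\alpha\rvert\ge hs/(2C_0),
\]
which proves (i). For (ii), take $\gamma=\sum_i\xi_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (i) follows from Proposition~\ref{prop:facts}(ii) and Lemma~\ref{lem:balanced}(i).

Let $Q$ be acyclic and Euclidean, and write $\alpha=\dim V=\dim T+m\delta$ as in Proposition~\ref{prop:facts}(iv). Suppose that $T$ has no indecomposable summand of nonzero defect and length at least $s_0$. Then its summands come from a finite list depending only on $Q$, and Lemma~\ref{lem:balanced} proves the theorem.

Otherwise $m=0$ and Lemma~\ref{lem:long} gives $\alpha=\beta+\gamma$. Choose any orthogonal decompositions $V_x=U_x\oplus U_x'$ with $\dim U_x=\beta_x$. Apply Lemma~\ref{lem:balanced}(ii) to the compression of $V$ to $U$. Extend the perturbation by zero and the similarity by the identity on $U'$. We obtain $V\near{\eps/2,K_1}W$, with $K_1\le\exp(\eps^{-C})$, where the compression of $W$ to $U$ is
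\[
\bigoplus\nolimits_{j=1}^NM_j\otimes H_j,\qquad N\le\eps^{-C},\quad\lvert M_j\rvert\le C,\quad\partial(\dim M_j)=0 .
\]
Here the exceptional summands are counted among the $M_j$.

The maps between $U$ and $U'$ may have large norm, but they have low rank. The subspaces
\begin{equation}\label{eq:coupling}
P_UW_a(U'_{ta})\subseteq U_{ha},\qquad P_UW_a^*(U'_{ha})\subseteq U_{ta},\qquad a\in Q_1,
\end{equation}
have total dimension at most $2\lvert Q_1\rvert\lvert\gamma\rvert$. Expand their vectors in fixed bases of the spaces of the $M_j$, and let $H_j'\subseteq H_j$ be the span of the coefficients that occur. Then $\dim H_j'\le C\lvert\gamma\rvert$, and the subspaces \eqref{eq:coupling} lie in $\bigoplus_jM_j\otimes H_j'$. Consequently
\[
Z=\bigoplus\nolimits_jM_j\otimes(H_j')^\perp
\]
is invariant under all $W_a$ and $W_a^*$. So $W=Z\oplus W'$ orthogonally, and $Z$ is already a sum of blocks of bounded size. The dimension vector $\alpha'$ of $W'$ satisfies
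\begin{equation}\label{eq:ratio}
\partial\alpha'=\partial\alpha\ne0,\qquad\lvert\alpha'\rvert\le C(N+1)\lvert\gamma\rvert\le\eps^{-C}\lvert\partial\alpha'\rvert .
\end{equation}

Since $\partial\alpha'\ne0$, there is a rigid representation $T'$ of dimension $\alpha'$. Either its summands come from the finite list above, or Lemma~\ref{lem:long}(i) applies to it. In the second case, \eqref{eq:ratio} shows that its summands have size at most $d=\eps^{-C}$ and that their nonzero defects have the same sign. We have $\lVert W'\rVert\le2K_1^2$. Apply Lemma~\ref{lem:balanced}(i) in the first case, and Lemma~\ref{lem:reflect} in the second, to the contraction $W'/(2K_1^2)$ with tolerance $\eps/(4K_1^4)$. In both cases the similarity constant is at most $\exp(\eps^{-C})$, and the block size is unaffected by the smaller tolerance. The theorem follows from \eqref{eq:compose}.

Finally, let $Q$ be an oriented cycle. Replace one arrow $a:x\to y$ by two arrows $a':x\to z$ and $a'':y\to z$, where $z$ is a new vertex. The new quiver is acyclic and Euclidean. Extend $V$ by $V_z=V_y$, $V_{a'}=V_a$, and $V_{a''}=I$. Let $W$ be a perturbation within $\eps/4$ that has the required decomposition. Then $W_{a''}$ is invertible, and $W_a=W_{a''}^{-1}W_{a'}$ is within $\eps$ of $V_a$ and respects the decomposition.
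\end{proof}

\section{Random representations of wild quivers}\label{sec:wild}

For the remaining quivers, a volume count shows that small blocks are out of reach whatever change of basis is allowed. The method is that of Herrero and Szarek \cite{HS}.

\begin{theorem}\label{thm:wild}
Let $Q$ be wild and let $\alpha$ be a dimension vector with $q(\alpha)<0$. There are $\eps_0,c_0>0$ such that for all large $m$ there is a contraction $V$ of dimension $m\alpha$ with the following property: every representation within $\eps_0$ of $V$ has an indecomposable summand of size at least $c_0m$.
\end{theorem}

\begin{proof}
Constants here depend on $\alpha$. By continuity there is $c>0$ such that $\langle\beta,\gamma\rangle\le-cm^2$ whenever $\beta+\gamma=m\alpha$ and $\lvert\beta-m\alpha/2\rvert\le cm$. Call a dimension vector $\beta\le m\alpha$ in this range \emph{central}. Put
\[
k=\sum\nolimits_a\beta_{ta}\gamma_{ha},\qquad l=\sum\nolimits_x\beta_x\gamma_x,\qquad e=\dim_\R\F,
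\]
so that $cm^2\le k-l\le k\le Cm^2$.

Let $V$ have independent standard Gaussian entries over $\F$, divided by $\sqrt m$. For a suitable $C_1$, we have $\lVert V\rVert\le C_1$ with probability at least $1/2$. By \cite{Szarek}, for $0<\eta<1$ the product of the Grassmannians $\Gr(\beta_x,m\alpha_x)$ has an $\eta$-net in the gap metric with at most $(C/\eta)^{el}$ points. Suppose $\lVert V\rVert\le C_1$ and some representation within $\eta$ of $V$ has a subrepresentation of dimension $\beta$. Then a point of the net, with projections $P_x$, satisfies
\[
\lVert(I-P_{ha})V_aP_{ta}\rVert\le C\eta\quad\text{for all }a.
\]
For a fixed point of the net, these blocks multiplied by $\sqrt m$ form a standard Gaussian vector in $\F^k$. The inequalities force its length to be at most $C\eta m$, an event of probability at most $(C\eta m/\sqrt k)^{ek}\le(C\eta)^{ek}$. Summing over the net and over all central $\beta$ gives at most $C^{m^2}\eta^{cm^2}$. This is less than $1/2$ for a small fixed $\eta$. So there is $V$ with $\lVert V\rVert\le C_1$ such that no $W$ within $\eta$ of $V$ has a subrepresentation of central dimension.

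Decompose such a $W$ into indecomposables $W_j$, not necessarily orthogonal. The polytope defined by $0\le t_j\le1$ and $\sum_jt_j\dim W_j=m\alpha/2$ is nonempty. A vertex has at most $\lvert Q_0\rvert$ fractional coordinates. Rounding them down gives a subrepresentation whose dimension $\beta$ satisfies $\lvert\beta-m\alpha/2\rvert\le\lvert Q_0\rvert\max_j\lvert W_j\rvert$. As $\beta$ is not central, $\max_j\lvert W_j\rvert>cm/\lvert Q_0\rvert$. Now divide $V$ by $C_1$.
\end{proof}

\section{Systems of subspaces and flags}\label{sec:flags}

We return to Grassmannians. A \emph{system of type} $(p_1,\dots,p_s)$ in $\F^n$, with $p_i\ge2$, consists of $s$ flags
\[
\mathbf A_{i,1}\subseteq\dots\subseteq\mathbf A_{i,p_i-1}\subseteq\F^n,\qquad i=1,\dots,s,
\]
whose members have arbitrary dimensions. Thus $s$ subspaces form a system of type $(2,\dots,2)$. Two systems are \emph{within $\eps$} if corresponding members are within gap $\eps$. A matrix $g\in\operatorname{GL}_n(\F)$ \emph{splits the system into blocks of size $d$} if there is a partition $\F^n=\bigoplus_j\F^{n_j}$ with $n_j\le d$ such that $g\mathbf A=\bigoplus_j(g\mathbf A\cap\F^{n_j})$ for every member $\mathbf A$.

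\begin{theorem}\label{thm:flags}
Fix a type and let $\chi=2-\sum_{i=1}^s(1-1/p_i)$. The constants below depend only on the type.
\begin{enumerate}[\upshape (i)]
\item If $\chi>0$, every system is within $\eps$ of one that is split into blocks of size $C$ by a matrix of condition number at most $\eps^{-C}$. For three subspaces, blocks of size $2$ suffice.
\item If $\chi=0$, every system is within $\eps$ of one that is split into blocks of size $\eps^{-C}$ by a matrix of condition number at most $\exp(\eps^{-C})$. These types are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, and $(2,3,6)$.
\item If $\chi<0$, there are $\eps_1,c>0$ and systems with $n$ arbitrarily large such that no system within $\eps_1$ is split into blocks of size $cn$ by any invertible matrix.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Q$ be the star with arms of lengths $p_i-1$, oriented toward its center. It is Dynkin if $\chi>0$ and Euclidean if $\chi=0$. A system defines a contraction $V$ whose maps are the inclusions. For any representation $W$ of $Q$, let $J_x(W)$ be the composite map from the vertex $x$ to the center. If $W$ is within $\eps/C$ of $V$, then the $J_x(W)$ are close to the isometries $J_x(V)$, and their images form a system within $\eps$ of the given one. A decomposition of $W$ decomposes these images. So (i) and (ii) follow from Theorem~\ref{thm:main}, with $g$ the component of the similarity at the center. For three subspaces $Q$ has type $D_4$, and its indecomposables have dimension at most $2$ at the center.

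For (iii), put $p=\prod_ip_i$. Let $\alpha$ equal $p$ at the center and $jp/p_i$ at the $j$th vertex of the $i$th arm, counted from the tip. Then $q(\alpha)=p^2\chi/2<0$. Take $V$ from Theorem~\ref{thm:wild}. Since $\alpha$ increases along arrows, a perturbation of size $\eps_0/2$ makes every $V_a$ injective with singular values at least $\eps_0/2$. The maps $J_x=J_x(V)$ are then bounded above and below independently of $m$, and their images form a system.

Let $(\mathbf B_x)$ be a system within a small $\eps_1$ of this one. The maps $J_x'=P_{\mathbf B_x}J_x$ are isomorphisms onto $\mathbf B_x$ and are within $C\eps_1$ of $J_x$. Define $W_a$ by $J'_{ha}W_a=J'_{ta}$. Then
\[
J'_{ha}(W_a-V_a)=(J'_{ta}-J_{ta})-(J'_{ha}-J_{ha})V_a ,
\]
so $\lVert W-V\rVert\le C\eps_1\le\eps_0/2$. A splitting of $(\mathbf B_x)$ into blocks of size $cn$ would decompose $W$ into summands of size at most $\lvert Q_0\rvert cn$. As $n=mp$, this contradicts Theorem~\ref{thm:wild} for small $c$.
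\end{proof}

The quiver with two parallel arrows gives the following statement, in which no regularity of the pencil is assumed.

\begin{corollary}\label{cor:pencil}
Let $A,B\in\F^{m\times n}$ have norm at most $1$. There are $A',B'$ within $\eps$ of $A,B$ and invertible matrices $S_1,S_2$ with condition numbers at most $\exp(\eps^{-C})$ such that
\[
S_1(A'-zB')S_2=(A_1-zB_1)\oplus\dots\oplus(A_r-zB_r),
\]
where each block has at most $\eps^{-C}$ rows and columns. In particular, all Kronecker blocks of $A'-zB'$ have size at most $\eps^{-C}$. The constant $C$ is absolute.
\end{corollary}

Likewise, the cycles give approximate block diagonal forms for periodic eigenvalue problems. The star with four outgoing arrows gives a simultaneous block diagonal form for four matrices with the same number of columns, an approximate counterpart of the generalized \textsc{svd} of two.

\section{Comparison with existing works}\label{sec:existing}

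The closest algebraic result concerns \emph{amenable representation type}, introduced by Elek \cite{Elek}. There one asks that every module contain a submodule of small relative codimension that is a direct sum of modules of bounded size. Eckert \cite{Eckert} proved this for acyclic Euclidean quivers. For wild quivers, obstructions come from expanders \cite{Eckert,Elek,Reineke}. Theorems~\ref{thm:main} and \ref{thm:wild} draw the same dividing line for a different notion of approximation. Amenability permits errors of small rank and arbitrary norm, and it places no condition on the angles between summands. Here the error is small on every vector and the angles are controlled. For four subspaces of an infinite-dimensional Hilbert space, Enomoto and Watatani \cite{EW} found many indecomposable systems beyond the Gelfand--Ponomarev list. Their results concern exact isomorphism rather than approximation.

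The closest analytic results concern a single square matrix. Davies \cite{Davies} asked how well a matrix can be approximated by one with well-conditioned eigenvectors. Banks, Kulkarni, Mukherjee, and Srivastava \cite{BKMS} obtained the condition number $4n^{3/2}(1+1/\eps)$ from a complex Gaussian perturbation. Whether $n$ can be removed altogether was asked by Davidson, Herrero, and Salinas \cite{DHS}; see also \cite{BKMS,Marcoux}. Proposition~\ref{prop:single} gives a bound of that kind, with a much worse dependence on $\eps$ than in \cite{BKMS}. For us it is one ingredient. It accounts for the multiples of $\delta$, and all other dimension vectors require Theorem~\ref{thm:path} and the arguments of Section~\ref{sec:main}. The algebraic reduction of dimension $m\delta$ to a single matrix is classical \cite{DR,Kac}.

For $k=1$, Theorem~\ref{thm:zone} is the zone conjecture of Fejes T\'oth, proved by Jiang and Polyanskii \cite{JP}. The method of maximizing a polynomial to stay away from its zeros is due to Ortega-Moreno \cite{OM}, Zhao \cite{Zhao}, and Glazyrin, Karasev, and Polyanskii \cite{GKP}. We took the subdivision of unequal zones from \cite{GKP}. Our addition is the restriction to directions of bounded rank, which removes the dimension from the degree. Quantitative common complements were studied by Noethen \cite{Noethen}. Theorem~\ref{thm:zone} shows that $s$ real subspaces of equal dimension have a common complement at angle at least $\pi/(2s)$ from each, and that this is optimal.

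\section{Conclusions}

Two subspaces split exactly and orthogonally into pieces of dimension at most two. We have shown that an approximate, well-conditioned version of this fact holds for three and four subspaces, uniformly in all dimensions, and fails for five. For general quivers the boundary is the one between tame and wild representation type.

Two quantitative questions remain open. We do not know whether the condition number in Theorem~\ref{thm:main}(ii) can be made polynomial in $1/\eps$ for all Euclidean quivers, as the block size is. Also, our perturbations are defined by global maxima, so the proofs do not yield an efficient algorithm for finding them.

\end{document}
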